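\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\sP}{{\mathscr P}}
\newcommand{\Ent}{{\mathsf H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BS}{{\rm BS}}
\allowdisplaybreaks

\begin{document}

\title{Rank, rigidity, and Shannon orbit equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Shannon orbit equivalence detects the number of factors in a direct product of lamplighter groups, solvable Baumslag--Solitar groups, and hyperbolic polycyclic groups $\Zb^d\rtimes\Zb$. In particular there are infinitely many polycyclic groups no two of which are Shannon orbit equivalent. An infinite finitely generated solvable or linear group is Shannon orbit equivalent to $\Zb$ exactly when it is virtually nilpotent. For irreducible actions of products as above with $k\geq 2$ factors, Shannon orbit equivalence also recovers the entropies of the monodromies and, up to conjugacy, the induced $\Zb^k$-action. Under integrable orbit equivalence the free mixing actions of these amenable groups are superrigid among the free mixing actions of all finitely generated groups.
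\end{abstract}

\maketitle

The orbits of a free ergodic p.m.p.\ (probability-measure-preserving) action of a countably infinite amenable group reveal nothing further about either the action or the group, as Ornstein and Weiss proved \cite{OrnWei80}. One obtains a finer relation by requiring the two cocycles of an orbit equivalence to have finite Shannon entropy at each group element. This is Shannon orbit equivalence. Following work of Austin \cite{Aus16}, Kerr and Li showed that it preserves entropy for amenable groups that are neither locally finite nor virtually cyclic \cite{KerLi21}, and then for finitely generated virtually Abelian groups \cite{KerLi24}. The basic problem is to determine what else it preserves.

Much of the evidence has pointed towards flexibility. For transformations, Shannon orbit equivalence does not imply flip conjugacy \cite{CarJosLeMTes22} and does not preserve weak mixing \cite{OQu24}. Kerr and Li connected each odometer to the universal one \cite{KerLi24}, Naryshkin and Petrakos connected any two odometers \cite{NarPet26}, and Correia and Petrakos have done the same for any two rank-one systems \cite{CorPet26}. Call two groups Shannon orbit equivalent if they have free p.m.p.\ actions that are. Then $\Zb$ and $\Zb^2$ are Shannon orbit equivalent \cite{DelKoiLeMTes22,KerLi24}, whereas integrable orbit equivalence preserves growth by a theorem of Bowen \cite{Aus16b}. The standard obstructions in quantitative orbit equivalence of amenable groups, growth and the isoperimetric profile \cite{DelKoiLeMTes22,CorDum26}, are applied through estimates on the word length of the cocycles. An entropy bound supplies no such estimate, since it is unchanged if the values of the cocycle are replaced by arbitrarily long ones. One may thus wonder whether all infinite finitely generated amenable groups are Shannon orbit equivalent.

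We show that they are not, and that solvable groups in fact exhibit under Shannon orbit equivalence the kind of product rigidity that Monod and Shalom discovered for negatively curved groups under ordinary orbit equivalence \cite{MonSha06}. We say that a group is {\it of Sol type} if it is one of the following semidirect products $N\rtimes\Zb$:
\begin{enumerate}[label=(\alph*)]
\item a lamplighter group $F\wr\Zb$, where $F$ is a nontrivial finite Abelian group,
\item a Baumslag--Solitar group $\BS(1,n)=\Zb[1/n]\rtimes\Zb$, where $n\geq 2$,
\item a polycyclic group $\Zb^d\rtimes\Zb$, where $d\geq 2$ and the defining matrix has no eigenvalue of modulus one.
\end{enumerate}

\begin{theoremi}\label{T-rank}
Let $k,l\geq 0$. Let $G_0$ be a countable group and $G_1,\dots,G_k$ finitely generated groups of exponential growth. Let $H_0$ be a finitely generated virtually nilpotent group and $H_1,\dots,H_l$ groups of Sol type. If $G_0\times\dots\times G_k$ and $H_0\times\dots\times H_l$ are Shannon orbit equivalent, then $k\leq l$.
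\end{theoremi}

Thus the number of factors in a product of groups of Sol type, which we think of as its rank, is an invariant. For instance, the powers of a lattice in Sol are pairwise not Shannon orbit equivalent. All of these products have the same growth and the same isoperimetric profile, so those invariants do not separate them even under integrable orbit equivalence. Delabie, Koivisto, Le Ma\^{i}tre, and Tessera showed that $(\Zb/n\Zb)\wr\Zb$ and $\BS(1,n)$ are integrably orbit equivalent \cite{DelKoiLeMTes22}, and so for products of copies of these two groups the rank is a complete invariant.

The case $l=0$ says that a finitely generated group which is Shannon orbit equivalent to a virtually nilpotent one has subexponential growth. This leads to the following.

\begin{theoremi}\label{T-Z}
An infinite finitely generated group which is elementary amenable or linear is Shannon orbit equivalent to $\Zb$ if and only if it is virtually nilpotent.
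\end{theoremi}

In rank at least two we can also recover information about the actions. As in \cite{MonSha06}, a p.m.p.\ action of $G=G_1\times\dots\times G_k$ is {\it irreducible} if each $G_r$ acts ergodically. Mixing actions are irreducible when the factors are infinite. If each $G_r=N_r\rtimes\Zb$ is of Sol type, then a p.m.p.\ action $\alpha$ of $G$ induces an action $\bar\alpha$ of $\Zb^k$ on the space of ergodic components of $N_1\times\dots\times N_k$. We write $e(G_r)$ for the entropy of the monodromy of $G_r$. In the three cases above it equals $\log|F|$, $\log n$, and the sum of $\log|z|$ over the eigenvalues $z$ with $|z|>1$.

\begin{theoremi}\label{T-actions}
Let $G=G_1\times\dots\times G_k$ and $H=H_1\times\dots\times H_l$ be products of groups of Sol type, with $k\geq 2$. Let $\alpha$ and $\beta$ be free irreducible p.m.p.\ actions of $G$ and $H$ which are Shannon orbit equivalent. Then $k=l$ and, after reordering the factors of $H$,
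\begin{enumerate}[label={\rm(\roman*)}]
\item $e(G_r)=e(H_r)$ for $r=1,\dots,k$, and
\item $\bar\alpha$ and $\bar\beta$ are conjugate via an automorphism of $\Zb^k$ which is diagonal with entries $\pm1$.
\end{enumerate}
\end{theoremi}

Combining (i) with entropy invariance \cite{KerLi21}, and using the Ornstein--Weiss isomorphism theorem \cite{OrnWei87} for the converse, we obtain a classification of Bernoulli actions in which the group is allowed to vary. Among products of at least two solvable Baumslag--Solitar groups of the form (b), two Bernoulli actions are Shannon orbit equivalent if and only if the groups are isomorphic and the base entropies agree.

Part (ii) shows that there are invariants much finer than entropy. Let $G$ be a product of two groups of Sol type. Given an ergodic transformation $T$, let $G$ act through its quotient $\Zb^2$ by $(i,j)\mapsto T^{i+j}$, and let $\alpha_T$ be the product of this action with a fixed nontrivial Bernoulli action of $G$. The actions $\alpha_T$ are free and irreducible and all have the same entropy. If $\alpha_T$ and $\alpha_{T'}$ are Shannon orbit equivalent, then by (ii) the transformations $T$ and $T'$ are flip conjugate. In particular nonconjugate odometers, which Shannon orbit equivalence cannot distinguish over $\Zb$, give inequivalent actions of $G$.

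When the cocycles are integrable the whole action can be recovered. Belinskaya proved this for $\Zb$ \cite{Bel68}, while for $\Zb^2$ it fails even for bounded cocycles \cite{FieFri86}. Here conjugacy is understood to be via a group isomorphism.

\begin{theoremi}\label{T-integrable}
Let $G$ be a product of at least two groups of Sol type and $H$ a finitely generated group. Let $\alpha$ and $\beta$ be free p.m.p.\ actions of $G$ and $H$ which are integrably orbit equivalent. Suppose that either
\begin{enumerate}[label={\rm(\roman*)}]
\item $\alpha$ is irreducible and $H$ is a product of groups of Sol type, or
\item $\alpha$ and $\beta$ are mixing.
\end{enumerate}
Then $G$ and $H$ are isomorphic and $\alpha$ and $\beta$ are conjugate.
\end{theoremi}

These statements are modelled on the theorems of Monod and Shalom. Their proofs use bounded cohomology, which vanishes for amenable groups. Irreducibility cannot be dropped from (i), as one sees by taking products of the orbit equivalence between $(\Zb/n\Zb)\wr\Zb$ and $\BS(1,n)$.

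Our substitute for bounded cohomology is an entropy count (Lemma~\ref{L-main}). Think of an element of a group of Sol type as a tape together with the position of a head. When the cocycle is evaluated along a random word in $G_1$, the head moves and writes on the tape. The motion of the head carries no entropy, by the same phenomenon that underlies the vanishing of the invariant $h(\kappa)$ in \cite{KerLi24}. The information in the word must therefore be stored on the tape. Elements that commute with $G_1$ produce parallel paths, and all of these paths write essentially the same tape. At a large enough scale almost nothing that is written is later erased. If the heads of many parallel paths were far apart, then each new letter would be recorded in many different places, and a cocycle of finite entropy does not have room for this. So the other factors cannot move the head, and each factor needs a tape of its own. The use of a scale at which little is erased is adapted from the overlap arguments for multitape Turing machines of Aanderaa \cite{Aan74} and Paul, Seiferas, and Simon \cite{PauSeiSim81}. It is also close in spirit to the coarse differentiation of Eskin, Fisher, and Whyte \cite{EskFisWhy12}. The entropy of random products goes back to the theory of random walks \cite{KaiVer83}.

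Section~\ref{S-prelim} fixes notation. Theorems~\ref{T-rank} and \ref{T-Z} are proved in Section~\ref{S-rank}, Theorem~\ref{T-actions} in Section~\ref{S-irreducible}, and Theorem~\ref{T-integrable} in Section~\ref{S-integrable}.

\section{Preliminaries}\label{S-prelim}

Groups are countable, probability spaces are standard, and null sets are ignored. We write $\Ent(W)$ for the Shannon entropy of a random variable $W$ with countably many values, and $\Ent(W\,|\,\cdot\,)$ for its conditional versions. For an event $E$, let $W^E$ be the variable which equals $W$ on $E$ and a dummy symbol off $E$. If $\Ent(W)<\infty$ then
\begin{equation}\label{E-trunc}
\Ent(W^E)\to0\quad\text{as}\quad\mathbb P(E)\to0,
\end{equation}
at a rate depending only on the law of $W$. Indeed, for a finite set $U$ the variable $W^E$ is a function of $1_E$, $W^{\{W\notin U\}}$, and $W^{E\cap\{W\in U\}}$. The second of these has small entropy when $U$ is large, and for fixed $U$ the other two have small entropy when $\mathbb P(E)$ is small.

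Let $G\curvearrowright(X,\mu)$ be a p.m.p.\ action. A {\it cocycle} into a group $H$ is a measurable map $\kappa:G\times X\to H$ with $\kappa(gg',x)=\kappa(g,g'x)\kappa(g',x)$. It is {\it cohomologous} to each cocycle of the form $p(gx)\kappa(g,x)p(x)^{-1}$ with $p:X\to H$ measurable, and is a {\it coboundary} if it is cohomologous to the trivial cocycle. We call $\kappa$ {\it injective} if $g\mapsto\kappa(g,x)$ is injective for a.e.\ $x$, and {\it Shannon} if $\Ent(\kappa(g,\cdot))<\infty$ for all $g$. When $H$ is finitely generated, with word length $|\cdot|$, we call $\kappa$ {\it integrable} if $\int|\kappa(g,x)|\,d\mu<\infty$ for all $g$. Integrable cocycles are Shannon \cite[Lemma~2.1]{Aus16}.

Two free p.m.p.\ actions of $G$ and $H$ are {\it orbit equivalent} if their spaces can be identified in such a way that they have the same orbits. We will always make this identification. The equations $gx=\kappa(g,x)x$ and $hx=\lambda(h,x)x$ then define injective cocycles $\kappa:G\times X\to H$ and $\lambda:H\times X\to G$. The orbit equivalence is {\it Shannon}, or {\it integrable}, if both cocycles are.

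Now let $H=N\rtimes\Zb$ be of Sol type. We write $N$ additively and denote the defining automorphism, or {\it monodromy}, by $t$, so that $(y,q)(y',q')=(y+t^qy',q+q')$. There are separable complete normed Abelian groups $(V_+,|\cdot|_+)$ and $(V_-,|\cdot|_-)$, each with a bi-Lipschitz automorphism $t$ and a $t$-equivariant homomorphism from $N$, and there are constants $0<\theta<1$ and $C>0$, such that
\begin{gather}
|tv|_+\leq\theta|v|_+\quad(v\in V_+),\qquad|t^{-1}v|_-\leq\theta|v|_-\quad(v\in V_-),\label{E-contract}\\
\#\{y\in N:|y|_+\leq R\text{ and }|y|_-\leq R\}\leq e^{CR}\quad\text{for all }R\geq0.\label{E-ball}
\end{gather}
Norms are only required to be definite, symmetric, and subadditive. In case (a), where $N=F[t,t^{-1}]$, take $V_+=F((t))$ and $V_-=F((t^{-1}))$ with the norms $2^{-{\rm ord}}$ and $2^{\deg}$. In case (b), take the $n$-adic completion of $N$ and $\Rb$. In case (c), take the stable and unstable subspaces of $\Rb^d$ with adapted norms. In each case the set in \eqref{E-ball} is $\{0\}$ for small $R$ and its cardinality grows at most polynomially, which gives the stated bound. In particular $N$ embeds as a closed discrete subgroup of $V_+\times V_-$.

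We define
\[
e(H)=\sup_U\lim_{n\to\infty}\frac1n\log|U+tU+\dots+t^{n-1}U|,
\]
where $U$ ranges over the nonempty finite subsets of $N$. By a theorem of Peters \cite{Pet79} this is the topological entropy of the automorphism dual to $t$, and so it has the values given in the introduction. Groups of Sol type have exponential growth and no nontrivial finite normal subgroups. Since $N/(t-1)N$ is finite, every homomorphism $H\to\Zb$ vanishes on $N$.

Given a cocycle $\kappa:G\times X\to H$ we write $\kappa(g,x)^{-1}=(\Phi(g,x),Q(g,x))$. Here $\Phi$ is the tape and $Q$ is the head. The cocycle identity becomes
\begin{equation}\label{E-cocycle}
\begin{aligned}
Q(gg',x)&=Q(g',x)+Q(g,g'x),\\
\Phi(gg',x)&=\Phi(g',x)+t^{Q(g',x)}\Phi(g,g'x).
\end{aligned}
\end{equation}

\section{Rank and Shannon orbit equivalence}\label{S-rank}

Let $G\curvearrowright(X,\mu)$ be a p.m.p.\ action. A {\it stationary word} in $G$ is a stationary process $\omega=(\omega_i)_{i\in\Zb}$ with values in a finite subset of $G$, whose elements we call {\it letters}. In this context $x$ denotes a random point of $X$ with law $\mu$ which is independent of $\omega$. We set
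\[
g_n=\omega_n\cdots\omega_1,\qquad\sP_n=\sigma\big(x,(\omega_i)_{i\leq n}\big).
\]
Since the action preserves $\mu$, for all $n\geq0$ and $b\in G$ the pair $((\omega_{n+i})_i,bg_nx)$ has the same law as $(\omega,x)$. Moreover $\sP_n$ is generated by $bg_nx$ and $(\omega_i)_{i\leq n}$. Whenever a block length $\ell$ has been fixed we write
\[
\gamma_j=\omega_{(j+1)\ell}\cdots\omega_{j\ell+1},\qquad x_j=g_{j\ell}x\qquad(j\geq0).
\]

For a Shannon cocycle $\kappa$ the sequence $\Ent(\kappa(g_n,x))$ is finite and subadditive, and we put
\[
h_\omega(\kappa)=\lim_{n\to\infty}\frac1n\Ent(\kappa(g_n,x))=\inf_n\frac1n\Ent(\kappa(g_n,x)).
\]
For constant words in a virtually cyclic group this is, up to normalization, the quantity $h(\kappa)$ of \cite{KerLi24}. We say that $\kappa$ is {\it active} on a subgroup $K\leq G$ if for some stationary word in $K$ one has
\[
\limsup_{n\to\infty}\frac1n\Ent(\kappa(g_n,x)\,|\,\sP_0)>0.
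\]

\begin{lemma}\label{L-word}
Let $S$ be a nonempty finite subset of $G$ and set $h=\lim_n\frac1n\log|S^n|$. Then there is a stationary word with letters in $S$ such that $\Ent(g_n\,|\,\sP_0)\geq hn$ for all $n$.
\end{lemma}

\begin{proof}
Order $S$, and call a word {\it minimal} if it is lexicographically least among the words of the same length with the same product. Subwords of minimal words are minimal, and there are $|S^n|$ minimal words of length $n$. As in the proof of the variational principle, we average the shifts of the uniform distribution on these words and pass to a limit point. This gives a stationary process of entropy at least $h$ all of whose finite subwords are minimal. The product $g_n$ then determines $\omega_1,\dots,\omega_n$, so that $\Ent(g_n\,|\,\sP_0)=\Ent(\omega_1,\dots,\omega_n\,|\,(\omega_i)_{i\leq0})\geq hn$.
\end{proof}

The next lemma extends the vanishing of $h(\kappa)$ for virtually Abelian targets in \cite{KerLi24}.

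\begin{lemma}\label{L-nilpotent}
If $\kappa$ is a Shannon cocycle into a virtually nilpotent group $H$, then $h_\omega(\kappa)=0$ for every stationary word $\omega$.
\end{lemma}

\begin{proof}
The assertion is clear for finite $H$. We use induction along the lower central series of a nilpotent normal subgroup of finite index. It is then enough to treat the following situation: $A$ is an Abelian normal subgroup of $H$, the conjugation action of $H$ on $A$ factors through a finite group $\Theta$ of automorphisms, and the cocycle $\bar\kappa$ into $H/A$ satisfies $h_\omega(\bar\kappa)=0$.

Fix a section $\sigma:H/A\to H$ and a block length $\ell$. Write $\kappa(\gamma_j,x_j)^{-1}=u_j\sigma(z_j)$ with $u_j\in A$ and $z_j\in H/A$. Then
\[
\kappa(g_{n\ell},x)^{-1}=\Big(\prod_{j<n}\vartheta_j(u_j)\Big)\sigma(z_0)\cdots\sigma(z_{n-1}),
\]
where $\vartheta_j\in\Theta$ is determined by $z_0,\dots,z_{j-1}$. By \eqref{E-trunc} there is a finite set $U\subseteq A$ with $\Ent(u_j^{\{u_j\notin U\}})\leq1$. Since $A$ is Abelian, the above product is determined by the variables $z_j$ and $u_j^{\{u_j\notin U\}}$ for $j<n$, together with the number of occurrences of each element of $\Theta\times U$ among the pairs $(\vartheta_j,u_j)$. Hence
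\[
\Ent(\kappa(g_{n\ell},x))\leq n\Ent(z_0)+n+|\Theta||U|\log(n+1).
\]
Thus $h_\omega(\kappa)\leq(\Ent(\bar\kappa(g_\ell,x))+1)/\ell$, which tends to zero as $\ell\to\infty$.
\end{proof}

\begin{lemma}\label{L-capacity}
Let $\kappa$ be a Shannon cocycle into a group $H$ of Sol type. Suppose that for all $g$ in a subgroup $K\leq G$ one has $Q(g,x)=\chi(g)+f(gx)-f(x)$, where $\chi:K\to\Zb$ is a homomorphism and $f:X\to\Zb$ is measurable. Let $d\in\{-1,0,1\}$ and let $\omega$ be a stationary word in $K$ all of whose letters $s$ satisfy $\chi(s)=d$. Then
\[
\limsup_{n\to\infty}\frac1n\Ent(\kappa(g_n,x)\,|\,x)\leq|d|\,e(H).
\]
In particular, if the restriction of $Q$ to $K$ is a coboundary then $\kappa$ is not active on $K$.
\end{lemma}

\begin{proof}
Fix a block length $\ell$ and put $u_j=\Phi(\gamma_j,x_j)$. By \eqref{E-cocycle},
\[
\Phi(g_{n\ell},x)=t^{-f(x)}\sum_{j<n}t^{dj\ell+f(x_j)}u_j.
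\]
By \eqref{E-trunc} we can choose $R\in\Nb$ and a finite set $0\in U\subseteq N$ so that the events $E_j=\{u_j\notin U\text{ or }|f(x_j)|>R\}$ satisfy $\Ent(u_j^{E_j})\leq1$. Suppose that we are given $x$ along with $Q(\gamma_j,x_j)$ and $u_j^{E_j}$ for $j<n$. Then we know $Q(g_{n\ell},x)$ and every $f(x_j)$, and hence every term of the sum for which $E_j$ occurs. The sum of the remaining terms lies in $\sum_{j<n}t^{dj\ell}U'$, where $U'=\bigcup_{|r|\leq R}t^rU$. The cardinality of this set is polynomially bounded in $n$ if $d=0$, and is at most $|U'+tU'+\dots+t^{n\ell-1}U'|$ if $d=\pm1$. Therefore
\[
\Ent(\kappa(g_{n\ell},x)\,|\,x)\leq n\Ent(Q(g_\ell,x))+n+|d|\,e(H)n\ell+o(n).
\]
Appending fewer than $\ell$ letters adds a bounded amount of entropy. So the limit supremum in the statement is at most $(\Ent(Q(g_\ell,x))+1)/\ell+|d|\,e(H)$. Now let $\ell\to\infty$ and apply Lemma~\ref{L-nilpotent} to $Q$.
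\end{proof}

\begin{lemma}\label{L-spread}
Suppose that $G\curvearrowright(X,\mu)$ is ergodic. Let $K'$ be a normal subgroup of $G$ and $Q:G\times X\to\Zb$ a cocycle whose restriction to $K'$ is not a coboundary. Then for all $L,M\in\Nb$ and $\delta>0$ there are $b_1,\dots,b_M\in K'$ such that
\[
\mu\big(\{x:|Q(b_m,x)-Q(b_{m'},x)|\leq L\text{ for some }m\neq m'\}\big)<\delta.
\]
\end{lemma}

\begin{proof}
Let $G$ act on $X\times\Zb$ by $g(x,q)=(gx,q+Q(g,x))$. This preserves the product of $\mu$ with counting measure. Suppose that $\xi\in L^2(X\times\Zb)$ is nonzero and $K'$-invariant. Choose summable weights $c_g>0$ and set $\xi'=\sum_{g\in G}c_g|\xi|\circ g$. This function is $K'$-invariant by normality, and by ergodicity $\xi'(x,\cdot)$ is a nonzero element of $\ell^2(\Zb)$ for a.e.\ $x$. If $f(x)$ is the least integer at which $\xi'(x,\cdot)$ is maximal, then $Q(b,x)=f(bx)-f(x)$ for $b\in K'$, contrary to hypothesis.

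So there are no nonzero $K'$-invariant vectors. Let $\eta$ be the indicator function of $X\times\{0,\dots,L\}$. The element of least norm in the closed convex hull of its $K'$-orbit is invariant and hence is zero. Thus there is a finitely supported probability measure $p$ on $K'$ with $\|\sum_bp(b)\,\eta\circ b\|^2<\delta/M^2$. Since
\[
\langle\eta\circ b,\eta\circ b'\rangle\geq\mu(\{x:|Q(b,x)-Q(b',x)|\leq L\}),
\]
if $b_1,\dots,b_M$ are drawn independently from $p$ then the measure in the statement has expectation less than $\delta$.
\end{proof}

We now come to the main lemma.

\begin{lemma}\label{L-main}
Let $G=K\times K'$ act ergodically on $(X,\mu)$. Let $\kappa$ be a Shannon cocycle into a group of Sol type which is active on $K$. Then the restriction of $Q$ to $K'$ is a coboundary.
\end{lemma}

\begin{proof}
Suppose not. Fix a stationary word $\omega$ in $K$ and an $h>0$ such that
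\begin{equation}\label{E-fresh}
\Ent(\kappa(g_\ell,x)\,|\,\sP_0)\geq h\ell
\end{equation}
for infinitely many $\ell$. Set $a=h_\omega(\kappa)$. Fix $M\in\Nb$ with $Mh>a+1$, and then $\eps>0$ with $(1+2M+6M^2)\eps<1$.

We make four further choices, in the following order. First, using Lemma~\ref{L-nilpotent} for $Q$, take a block length $\ell\geq1/\eps$ which satisfies \eqref{E-fresh} and
\begin{equation}\label{E-ell}
\Ent(\kappa(g_\ell,x))\leq(a+\eps)\ell,\qquad\Ent(Q(g_\ell,x))\leq\eps\ell.
\end{equation}
Second, take a finite set $0\in U\subseteq N$ such that $u=\Phi(g_\ell,x)$ satisfies $\Ent(u^{\{u\notin U\}})\leq1$, and let $C_U$ bound both norms $|\cdot|_\pm$ on $U$. Third, take an integer $L\geq4CC_UM^2/(1-\theta)$. Fourth, take $\delta>0$ with $\delta\log|U|\leq1$, and let $b_1,\dots,b_M\in K'$ be as in Lemma~\ref{L-spread} for $L$, $M$, and $\delta$. All of these data now stay fixed while $n\to\infty$.

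\smallskip
{\it Step 1: parallel paths.} For $1\leq m\leq M$ and $j\geq0$ put
\[
Z_j^m=\kappa(\gamma_j,b_mx_j),\qquad u_j^m=\Phi(\gamma_j,b_mx_j),\qquad q_j^m=Q(g_{j\ell}b_m,x).
\]
Let $v_j^m$ equal $u_j^m$ if $u_j^m\in U$ and $0$ otherwise. Each $Z_j^m$ has the law of $\kappa(g_\ell,x)$ and is $\sP_{(j+1)\ell}$-measurable, and $\Ent(Z_j^m\,|\,\sP_{j\ell})\geq h\ell$ by \eqref{E-fresh}. Since $b_m$ commutes with $K$, from \eqref{E-cocycle} we get
\begin{gather}
q_j^m=Q(g_{j\ell},x)+Q(b_m,x_j),\qquad q_{j+1}^m=q_j^m+Q(\gamma_j,b_mx_j),\label{E-heads}\\
\Phi(b_m,x)+\sum_{j<n}t^{q_j^m}u_j^m=\Phi(g_{n\ell},x)+t^{Q(g_{n\ell},x)}\Phi(b_m,x_n).\label{E-rectangle}
\end{gather}

Let $J_0$ be the random variable that lists, for all $m$ and all $j<n$,
\[
\kappa(b_m,x),\qquad\kappa(b_m,x_n),\qquad Q(\gamma_j,b_mx_j),\qquad(u_j^m)^{\{u_j^m\notin U\}}.
\]
Then $\Ent(J_0)\leq Mn(\eps\ell+1)+O(1)\leq2M\eps n\ell+O(1)$. By \eqref{E-heads}, $J_0$ determines $Q(g_{n\ell},x)$ and the $q_j^m$ for $j\leq n$. Given $J_0$, the variables $Z_j^m$ and $v_j^m$ determine each other for $j<n$. By \eqref{E-rectangle}, each of the sums
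\[
Y^m=\sum_{j<n}t^{q_j^m}v_j^m
\]
differs from $\Phi(g_{n\ell},x)$ by an element of $N$ that is determined by $J_0$. In particular $J_0$ determines $Y^m-Y^1$. In the rest of the proof $j$ ranges over $0,\dots,n-1$.

\smallskip
{\it Step 2: cutting the tape into tiles.} For $r\in\Zb$ define the {\it carries}
\[
c_r^m=\sum_{j:\,q_j^m<r}t^{q_j^m}v_j^m-\sum_{j:\,q_j^1<r}t^{q_j^1}v_j^1,
\]
and put $w(r)=\sum_{m,j}\theta^{|q_j^m-r|}$, which is a function of $J_0$. Consider two outcomes with the same value of $J_0$, and let $\Delta$ be the difference between their values of $c_r^m$. By definition $\Delta$ is a sum of terms $t^qy$ with $y\in U-U$, one for each of the positions $q=q_j^m$ and $q=q_j^1$ with $q<r$. Since the two outcomes have the same value of $Y^m-Y^1$, the element $\Delta$ is also a sum of such terms over the positions $q\geq r$. By \eqref{E-contract}, the first expression gives $|t^{-r}\Delta|_-\leq2C_Uw(r)$ and the second gives $|t^{-r}\Delta|_+\leq2C_Uw(r)$. It follows from \eqref{E-ball} that, for a given value of $J_0$, the carry $c_r^m$ takes at most $\exp(2CC_Uw(r))$ values.

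We have $\sum_{r\in\Zb}w(r)\leq2Mn/(1-\theta)$. So we can choose, as a function of $J_0$, a coset $\Lambda$ of $L\Zb$ with $\sum_{r\in\Lambda}w(r)\leq2Mn/((1-\theta)L)$. Let $J$ consist of $J_0$ together with the carries $c_r^m$ for all $m$ and all $r\in\Lambda$. Our choice of $L$ gives $\Ent(J\,|\,J_0)\leq n\leq\eps n\ell$, and hence
\begin{equation}\label{E-J}
\Ent(J)\leq3M\eps n\ell+O(1).
\end{equation}

Call the intervals $\tau=[r,r+L)$ with $r\in\Lambda$ {\it tiles}, and for each tile set
\[
W_\tau^m=(v_j^m)_{j:\,q_j^m\in\tau},\qquad W_\tau=(W_\tau^1,\dots,W_\tau^M),\qquad Y_\tau^m=\sum_{j:\,q_j^m\in\tau}t^{q_j^m}v_j^m.
\]
Once the value of $J$ is fixed, so are the tiles and the index sets in these formulas. Moreover $Y_\tau^m$ is then a function of $W_\tau^m$, and the difference $Y_\tau^m-Y_\tau^1=c_{r+L}^m-c_r^m$ is constant.

For a family of variables $A=(A_\tau)$ indexed by the tiles, we write $\Ent^*(A)$ for the average over the values $\iota$ of $J$ of the sum $\sum_\tau\Ent(A_\tau\,|\,J=\iota)$. We will estimate $\Ent^*(W)$ in two ways.

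\smallskip
{\it Step 3: the upper bound.} By subadditivity and \eqref{E-ell},
\[
\Ent^*(Y_\bullet^m)\leq\Ent^*(W^m)\leq\sum_j\Ent(v_j^m)\leq(a+\eps)n\ell.
\]
On the other hand $Y^m=\sum_\tau Y_\tau^m$, and $Y^m$ and $J$ together determine $\kappa(g_{n\ell},x)$. Therefore
\[
\Ent^*(Y_\bullet^m)\geq\Ent(Y^m\,|\,J)\geq\Ent(\kappa(g_{n\ell},x))-\Ent(J)\geq an\ell-\Ent(J).
\]
Thus $\Ent^*(W^m)-\Ent^*(Y_\bullet^m)\leq\eps n\ell+\Ent(J)$. This is the sense in which little is erased.

Conditionally on $J=\iota$, the variables $Y_\tau^m$ and $Y_\tau^1$ determine each other, and so
\[
\Ent(W_\tau)\leq\Ent(Y_\tau^1)+\sum_m\Ent(W_\tau^m\,|\,Y_\tau^m)=\Ent(Y_\tau^1)+\sum_m\big(\Ent(W_\tau^m)-\Ent(Y_\tau^m)\big).
\]
Summing over $\tau$ and averaging over $\iota$ yields
\begin{equation}\label{E-upper}
\Ent^*(W)\leq(a+\eps)n\ell+M\big(\eps n\ell+\Ent(J)\big).
\end{equation}

\smallskip
{\it Step 4: the lower bound.} Condition on $J=\iota$ and reveal the entries of $W_\tau$ in order of increasing $j$. The entries with index less than $j$ are $\sP_{j\ell}$-measurable, and so the chain rule gives
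\[
\Ent(W_\tau\,|\,J=\iota)\geq\sum_j\Ent\big((v_j^m)_{m:\,q_j^m\in\tau}\,\big|\,\sP_{j\ell},\,J=\iota\big).
\]
Let $E_j$ be the event that $q_j^1,\dots,q_j^M$ lie in distinct tiles. It is determined by $J$. By \eqref{E-heads} we have $q_j^m-q_j^{m'}=Q(b_m,x_j)-Q(b_{m'},x_j)$, and $x_j$ has law $\mu$, so that $\mathbb P(E_j)\geq1-\delta$. When $E_j$ occurs, the sum over $\tau$ of the $j$th terms on the right above equals $\sum_m\Ent(v_j^m\,|\,\sP_{j\ell},J=\iota)$. Each $v_j^m$ takes at most $|U|$ values, and so on averaging over $\iota$ we obtain
\[
\Ent^*(W)\geq\sum_{m,j}\big(\Ent(v_j^m\,|\,\sP_{j\ell},J)-\delta\log|U|\big)\geq\sum_{m,j}\big(\Ent(Z_j^m\,|\,\sP_{j\ell},J)-1\big).
\]
Since $Z_j^m$ is $\sP_{(j+1)\ell}$-measurable,
\begin{align*}
\Ent(Z_j^m\,|\,\sP_{j\ell})-\Ent(Z_j^m\,|\,\sP_{j\ell},J)&=\Ent(J\,|\,\sP_{j\ell})-\Ent(J\,|\,\sP_{j\ell},Z_j^m)\\
&\leq\Ent(J\,|\,\sP_{j\ell})-\Ent(J\,|\,\sP_{(j+1)\ell}).
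\end{align*}
The sum over $j$ of the last expression telescopes and is at most $\Ent(J)$. Hence
\begin{equation}\label{E-lower}
\Ent^*(W)\geq M\big(hn\ell-\Ent(J)-\eps n\ell\big).
\end{equation}

Combine \eqref{E-J}, \eqref{E-upper}, and \eqref{E-lower}, divide by $n\ell$, and let $n\to\infty$. We get $Mh\leq a+(1+2M+6M^2)\eps<a+1$, which contradicts the choice of $M$.
\end{proof}

For a cocycle $\kappa$ into a direct product we write $\kappa_i$ for its components, and $\Phi_i$ and $Q_i$ for the coordinates of those whose target is of Sol type. For a product $G$ we write $\widehat G_r$ for the product of the factors other than $G_r$.

\begin{lemma}\label{L-match}
Let $G=G_0\times\dots\times G_k$ and $H=H_0\times\dots\times H_l$ be as in Theorem~\ref{T-rank}. Let $\kappa:G\times X\to H$ be an injective Shannon cocycle for an ergodic p.m.p.\ action of $G$. Then there is an injective map $i:\{1,\dots,k\}\to\{1,\dots,l\}$ such that, for each $r$, the cocycle $\kappa_{i(r)}$ is active on $G_r$ and the restriction of $Q_{i(r)}$ to $\widehat G_r$ is a coboundary.
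\end{lemma}

\begin{proof}
Let $1\leq r\leq k$. Applying Lemma~\ref{L-word} to a generating set of $G_r$ gives a stationary word in $G_r$ and an $h>0$ with $\Ent(g_n\,|\,\sP_0)\geq hn$. By injectivity $x$ and $\kappa(g_n,x)$ determine $g_n$, so that
\begin{equation}\label{E-inj}
hn\leq\Ent(g_n\,|\,\sP_0)\leq\sum_i\Ent(\kappa_i(g_n,x)\,|\,\sP_0).
\end{equation}
The term with $i=0$ is $o(n)$ by Lemma~\ref{L-nilpotent}. So there is an $i(r)\geq1$ such that $\kappa_{i(r)}$ is active on $G_r$. By Lemma~\ref{L-main} the restriction of $Q_{i(r)}$ to $\widehat G_r$ is a coboundary. By Lemma~\ref{L-capacity}, $\kappa_{i(r)}$ is then not active on $G_{r'}$ for any $r'\neq r$. Hence $i$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-rank}]
Let $\kappa$ be the cocycle of a Shannon orbit equivalence from the first product to the second. By concavity of entropy, $\kappa$ is still Shannon on almost every ergodic component of the action. Apply Lemma~\ref{L-match} to such a component.
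\end{proof}

Note that only one of the two cocycles was required to be Shannon. In the next proof, the positive direction is a variant of the F{\o}lner tiling constructions in \cite{DelKoiLeMTes22}.

\begin{proof}[Proof of Theorem~\ref{T-Z}]
A finitely generated group which is elementary amenable or linear is either virtually nilpotent or of exponential growth \cite{Cho80,Tit72,Mil68,Wol68}. In the second case it is not Shannon orbit equivalent to $\Zb$, by Theorem~\ref{T-rank} with $k=1$ and $l=0$.

Conversely, let $G$ be infinite, finitely generated, and virtually nilpotent. Fix a finite symmetric generating set $S$ and write $B(r)$ for the ball of radius $r$. Since $\log|B(2^n)|=O(n)$, there are integers $2^n\leq r_n<2^{n+1}$ with $|B(r_n+1)|/|B(r_n)|=1+O(n2^{-n})$. Let $G$ act on $X=[0,1]^G$ by the Bernoulli action, and label each point by its coordinate at the identity. Let $c_n(x)$ be the point of $B(r_n)x$ with the least label. For $s\in S$, the points $c_n(x)$ and $c_n(sx)$ can differ only if the least label on $B(r_n)x\cup B(r_n)sx$ is attained in the symmetric difference. This has probability $O(n2^{-n})$.

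Let $[x]_n$ be the set of $x'$ with $c_m(x')=c_m(x)$ for all $m\geq n$. These are the classes of an increasing sequence of equivalence relations, and $[x]_n\subseteq B(2^{n+2})x$. The set $D_n=\{x:Sx\not\subseteq[x]_n\}$ has measure $O(n2^{-n})$, and so the union of these relations is the orbit relation. We order the classes recursively. Order each $[x]_1$ by the labels, and order $[x]_{n+1}$ by concatenating the classes $[x']_n$ that it contains according to their least labels.

Since $G$ is infinite, each class $[x]_n$ meets $D_n$. So the set of last points of these classes has measure at most $\mu(D_n)$, as does the set of first points. It follows that almost every orbit is ordered like $\Zb$, and the successor map $T$ has the same orbits as $G$. Outside of a set of measure $O(n2^{-n})$, we have $Tx\in B(2^{n+2})x$ and $sx=T^ix$ with $|i|\leq|B(2^{n+2})|$. Thus each of the two cocycles, evaluated at a generator, is a variable $W$ for which there are sets $A_n$ with $\log|A_n|=O(n)$ and $\mu(W\notin A_n)=O(n2^{-n})$. The least $\nu$ with $W\in A_\nu$ has finite mean and hence finite entropy, and $\Ent(W\,|\,\nu)=O(\mathbb E\nu)$. So both cocycles are Shannon.
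\end{proof}

\section{Irreducible actions}\label{S-irreducible}

\begin{lemma}\label{L-head}
Let $k\geq2$. Let $G=G_1\times\dots\times G_k$ be a product of finitely generated groups of exponential growth and $H=H_1\times\dots\times H_k$ a product of groups of Sol type. Let $\kappa:G\times X\to H$ be an injective Shannon cocycle for an irreducible p.m.p.\ action of $G$. Then, after reordering the factors of $H$, for each $r$ there are a measurable map $f_r:X\to\Zb$ and a nonzero homomorphism $\chi_r:G\to\Zb$ vanishing on $\widehat G_r$ such that
\[
Q_r(g,x)=\chi_r(g)+f_r(gx)-f_r(x)\qquad(g\in G).
\]
\end{lemma}

\begin{proof}
The map $i$ of Lemma~\ref{L-match} is now a bijection, and we may assume that it is the identity. Choose $f_r$ so that the cocycle $Q'(g,x)=Q_r(g,x)-f_r(gx)+f_r(x)$ vanishes on $\widehat G_r$. For $g\in G_r$ and $b\in\widehat G_r$ we have $Q'(g,bx)=Q'(gb,x)=Q'(bg,x)=Q'(g,x)$. Since $\widehat G_r$ acts ergodically, $Q'(g,\cdot)$ is constant. So $Q'$ is a homomorphism $\chi_r$. It is nonzero by Lemma~\ref{L-capacity}, because $\kappa_r$ is active on $G_r$.
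\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-actions}]
By Theorem~\ref{T-rank} we have $k=l$. Let $\pi:G\to\Zb^k$ and $\pi':H\to\Zb^k$ be the quotient maps, and let $\kappa$ and $\lambda$ be the cocycles of the orbit equivalence. Every homomorphism from $G$ or $H$ to $\Zb$ factors through $\pi$ or $\pi'$. So Lemma~\ref{L-head}, applied to both cocycles, gives integer matrices $A$ and $A'$ and measurable maps $f,f':X\to\Zb^k$ with
\begin{align*}
\pi'(\kappa(g,x))&=A\pi(g)+f(gx)-f(x),\\
\pi(\lambda(h,x))&=A'\pi'(h)+f'(hx)-f'(x).
\end{align*}
After reordering the factors of $H$ we may assume that $A$ is diagonal. Substituting $h=\kappa(g,x)$ gives $(I-A'A)\pi(g)=F(gx)-F(x)$, where $F=A'f+f'$. The laws of the right side form a tight family as $g$ varies, and so the homomorphism on the left is bounded and hence zero. Thus $A'A=I$, and $A=A'$ is diagonal with entries $\pm1$.

To prove (i), fix $r$ and a nonempty finite subset $U$ of $N_r$. Put $S=\{(u,1):u\in U\}\subseteq G_r$, so that $|S^n|=|U+tU+\dots+t^{n-1}U|$. Let $h$ and $\omega$ be given by Lemma~\ref{L-word}. On the letters of $\omega$, the homomorphism $\chi_r$ is constantly $1$ or constantly $-1$, and $\chi_i$ vanishes for $i\neq r$. By Lemma~\ref{L-capacity}, the right side of \eqref{E-inj} is therefore at most $e(H_r)n+o(n)$. So $h\leq e(H_r)$, and taking the supremum over $U$ gives $e(G_r)\leq e(H_r)$. The same argument applied to $\lambda$ gives the reverse inequality.

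To prove (ii), let $G$ and $H$ act on $X\times\Zb^k$ by $g(x,q)=(gx,q+\pi(g))$ and $h(x,q)=(hx,q+\pi'(h))$. The measure-preserving bijection $\Psi(x,q)=(x,Aq+f(x))$ satisfies $\Psi(g(x,q))=\kappa(g,x)\Psi(x,q)$, and so it carries $G$-orbits onto $H$-orbits. It also intertwines translation by $v\in\Zb^k$ with translation by $Av$. Restriction to $X\times\{0\}$ identifies the $G$-invariant functions on $X\times\Zb^k$ with the $(\ker\pi)$-invariant functions on $X$, and under this identification the translations implement $\bar\alpha$. The same holds for $H$ and $\bar\beta$. Hence $\Psi$ induces a nonsingular conjugacy between $\bar\alpha$ and $\bar\beta$ via $A$. It preserves measure, since an ergodic action has at most one invariant probability measure in its measure class.
\end{proof}

\section{Integrable orbit equivalence}\label{S-integrable}

With integrability we can untwist the tape as well as the head.

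\begin{lemma}\label{L-untwist}
In the setting of Lemma~\ref{L-head}, if $\kappa$ is integrable then it is cohomologous to a homomorphism $G\to H$.
\end{lemma}

\begin{proof}
It is enough to treat each component $\kappa_r$. We drop the subscript $r$ from $\kappa_r$, $\Phi_r$, $Q_r$, $\chi_r$, and $f_r$, and write $N\rtimes\Zb$ for the target. Take $s\in G_r$ with $d=\chi(s)>0$. By the pointwise ergodic theorem $Q(s^n,x)/n$ converges a.e.\ as $n\to\infty$. The limit is $d$, because $(f(s^nx)-f(x))/n\to0$ in measure. Since $t$ is bi-Lipschitz on $V_\pm$, there is a constant $C'$ with $|\Phi(g,x)|_\pm\leq\exp(C'|\kappa(g,x)|)$. So by integrability, for each $g\in G$ and a.e.\ $x$ we have $|\Phi(g,s^nx)|_+\leq e^{o(n)}$. It follows from \eqref{E-contract} that $|t^{Q(s^n,x)}\Phi(g,s^nx)|_+$ decays exponentially in $n$.

Taking $g=s$, we see that
\[
\xi_+(x)=\lim_{n\to\infty}\Phi(s^n,x)=\sum_{j=0}^\infty t^{Q(s^j,x)}\Phi(s,s^jx)
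\]
exists in $V_+$. For $b\in\widehat G_r$, the relation $s^nb=bs^n$ and \eqref{E-cocycle} give
\[
\Phi(b,x)+t^{Q(b,x)}\Phi(s^n,bx)=\Phi(s^n,x)+t^{Q(s^n,x)}\Phi(b,s^nx).
\]
The last term tends to zero in $V_+$, so that $\xi_+(x)=\Phi(b,x)+t^{Q(b,x)}\xi_+(bx)$. Using $s^{-1}$ in place of $s$ we obtain a map $\xi_-:X\to V_-$ satisfying the same identity.

Set $V=V_+\times V_-$ and $\zeta(x)=t^{f(x)}(\xi_+(x),\xi_-(x))$. Since $Q(b,x)=f(bx)-f(x)$ for $b\in\widehat G_r$, we have
\[
\zeta(x)-\zeta(bx)=t^{f(x)}\Phi(b,x)\in N.
\]
The quotient $V/N$ is Polish and $\widehat G_r$ acts ergodically, so $\zeta$ is constant modulo $N$. Write $\zeta(x)=\zeta_0-y(x)$ with $y:X\to N$ measurable, and put $p(x)=(y(x),f(x))\in N\rtimes\Zb$. Then for $b\in\widehat G_r$,
\[
p(x)^{-1}p(bx)=\big(t^{-f(x)}(y(bx)-y(x)),f(bx)-f(x)\big)=\kappa(b,x)^{-1}.
\]
So the cocycle $p(gx)\kappa(g,x)p(x)^{-1}$ is trivial on $\widehat G_r$. As in the proof of Lemma~\ref{L-head}, its value at each $g\in G_r$ is then $\widehat G_r$-invariant and hence constant.
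\end{proof}

The following fact is standard (compare \cite{Pop07,Fur07}).

\begin{lemma}\label{L-conjugate}
Let $G$ and $H$ act freely on $(X,\mu)$ with the same orbits, preserving $\mu$. Suppose that the cocycle $\kappa:G\times X\to H$ is cohomologous to a homomorphism $\rho$. Then $\ker\rho$ is finite and there is a $\rho(G)$-invariant set of measure $1/|\ker\rho|$. If $\ker\rho$ is trivial, then $\rho$ is an isomorphism via which the actions are conjugate.
\end{lemma}

\begin{proof}
Write $\rho(g)=p(gx)\kappa(g,x)p(x)^{-1}$ and set $\psi(x)=p(x)x$. Then $\psi(gx)=\rho(g)\psi(x)$. The map $\psi$ sends each orbit into itself, and so by freeness its nonempty fibres are the orbits of $\ker\rho$. The space $X$ splits into countably many pieces on each of which $\psi$ is a measure-preserving injection, and hence $\int|\psi^{-1}(x)|\,d\mu=1$. Thus $\ker\rho$ is finite and the $\rho(G)$-invariant set $\psi(X)$ has measure $1/|\ker\rho|$. If the kernel is trivial, then $\psi$ is a measure-preserving bijection. In that case, for $h\in H$ and a.e.\ $x$ we have $h\psi(x)=\psi(gx)$ for some $g\in G$, so that $h=\rho(g)$ by freeness.
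\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-integrable}]
In case (i) the two products have the same number of factors by Theorem~\ref{T-rank}. Since $G$ has no nontrivial finite normal subgroups, Lemmas~\ref{L-untwist} and \ref{L-conjugate} give the conclusion.

In case (ii) we compose the orbit equivalence with its inverse, following Furman \cite{Fur99} and Monod and Shalom \cite{MonSha06}. Let $\kappa$ and $\lambda$ be the two cocycles. Let $G$ act on $(X\times X,\mu\times\mu)$ by
\[
g(x,x')=(\alpha_gx,\beta_{\kappa(g,x)}x').
\]
For a.e.\ $x$ the element $\kappa(g,x)$ leaves every finite subset of $H$ as $g\to\infty$. Since $\alpha$ and $\beta$ are mixing, testing on product functions and using dominated convergence shows that this action is mixing, and so it is irreducible. The formula
\[
\widetilde\kappa(g,(x,x'))=\lambda(\kappa(g,x),x')
\]
defines an injective cocycle into $G$ for this action. It is integrable, because by the cocycle identity $\int|\lambda(h,x')|\,d\mu(x')$ is bounded by a constant multiple of $|h|$. By Lemma~\ref{L-untwist}, $\widetilde\kappa$ is cohomologous to a homomorphism $\rho:G\to G$. Putting $h=\kappa(g,x)$, this means that there is a measurable map $P:X\times X\to G$ with
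\begin{equation}\label{E-P}
P(hx,hx')\,\lambda(h,x')\,P(x,x')^{-1}=\rho(\lambda(h,x))\qquad(h\in H).
\end{equation}

We now separate the variables by the weak mixing argument of Popa and Furman \cite{Pop07,Fur07}, in the asymmetric form found in \cite{BowTuc18}. The function $D(x,x',x'')=P(x,x')^{-1}P(x,x'')$ satisfies
\[
D(hx,hx',hx'')=\lambda(h,x')D(x,x',x'')\lambda(h,x'')^{-1}.
\]
So the set of $(x,\tilde x,x',x'')\in X^4$ with $D(x,x',x'')=D(\tilde x,x',x'')$ is $H$-invariant. It has positive measure because $G$ is countable, and hence it is conull because $\beta$ is mixing. Thus $D$ does not depend on $x$. Fixing a generic $x''$, we obtain a factorization $P(x,x')=p_1(x)p_2(x')$. Then \eqref{E-P} becomes
\[
p_2(hx')\lambda(h,x')p_2(x')^{-1}=p_1(hx)^{-1}\rho(\lambda(h,x))p_1(x).
\]
The two sides depend on different variables and so are constant. Therefore $\lambda$ is cohomologous to a homomorphism $\rho':H\to G$.

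By Lemma~\ref{L-conjugate}, with the roles of the groups reversed, the kernel of $\rho'$ is finite and there is a $\rho'(H)$-invariant set of measure $1/|\ker\rho'|$. Since $\rho'(H)$ is infinite and $\alpha$ is mixing, this set is conull. So $\ker\rho'$ is trivial, and the actions are conjugate by Lemma~\ref{L-conjugate}.
\end{proof}

Step~2 in the proof of Lemma~\ref{L-main} relies on a pair of norms that are contracted in opposite directions. A general polycyclic group of higher rank has no such pair, and our method does not answer the first of the following questions.

\begin{question}
Let $\Zb^k$ act faithfully on $\Zb^d$ by matrices which, apart from the identity, have no eigenvalue of modulus one. Is $k$ a Shannon orbit equivalence invariant within the class of such groups $\Zb^d\rtimes\Zb^k$?
\end{question}

\begin{question}
Are any two groups of Sol type Shannon orbit equivalent? If so, the rank is a complete invariant for their products.
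\end{question}

\end{document}
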